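\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{conjecture}[definition]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\lv}{\operatorname{lv}}
\newcommand{\vac}{\mathbf{1}}

\title[Reduction to rank two]{Reduction to rank two and the
Bonetti--Meneghelli--Rastelli conjecture for $G(m,m,r)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bonetti, Meneghelli and Rastelli conjectured that a complex reflection group
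$\Gamma\subset GL(\h)$ gives rise to a simple $N=2$ vertex operator superalgebra
with associated variety $(\h\oplus\h^*)/\Gamma$. We prove this for all the groups
$G(m,m,r)$. We define the algebra by screening operators and reduce its study to
parabolic subgroups of rank one, as Sugimoto and Li do for the multiplet
W-algebras, and of rank two. For $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$
and $G_{34}$ we prove everything except the normality of the associated variety.
\end{abstract}

\maketitle

\section{Introduction}

Vertex algebras cut out of free fields by screening operators are easy to define
and hard to study beyond rank one. For the multiplet W-algebras this difficulty was
overcome by the geometric construction of Feigin--Tipunin \cite{FT,Sug}, and
Sugimoto--Li \cite{SL} isolated the pattern that makes it work. One regards the
common kernel of the screening operators as the global sections of a sheaf of vertex
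algebras. After splitting the free fields along a root, all that must be checked is a
known result in rank one and a short computation with two roots. The rest is done by
$SL_2$-symmetries of the kernels, sheaf cohomology and self-duality. Here we carry
the reduction to rank one over to a setting with no Lie algebra and no flag variety.

Let $\Gamma\subset GL(\h)$ be an irreducible complex reflection group of rank $r$
with degrees $d_1,\dots,d_r$, and put $\M_\Gamma=(\h\oplus\h^*)/\Gamma$. For a vertex
superalgebra $V$, let $R(V)=V/C_2(V)$ be Zhu's Poisson algebra. Its reduced spectrum
is the \textit{associated variety} of $V$ \cite{Ar}. We consider the proposal of
Bonetti--Meneghelli--Rastelli in the following form.

\begin{conjecture}[{\cite[Section 1.1]{BMR}}]\label{conj}
There is a vertex operator superalgebra $\W_\Gamma$ such that:
\begin{enumerate}
\item[(a)] it is a conformal extension of the $N=2$ superconformal algebra of central
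charge $-3\sum_\ell(2d_\ell-1)$, contained in $r$ copies of the
$\beta\gamma bc$-system;
\item[(b)] its chiral and antichiral rings are $\C[\h]^\Gamma$ and $\C[\h^*]^\Gamma$;
\item[(c)] it is simple and strongly finitely generated;
\item[(d)] $R(\W_\Gamma)_{\mathrm{red}}\simeq\C[\M_\Gamma]$ as Poisson algebras.
\end{enumerate}
\end{conjecture}

When $\Gamma$ comes from a four-dimensional theory, (d) is an instance of the Higgs
branch conjecture \cite{BR}. For $\Gamma=\{\pm1\}$ the algebra is due to Adamovi\'c
\cite{Ad}, and it is itself a Feigin--Tipunin algebra \cite{CNS}. Explicit
constructions for the cyclic and dihedral groups, the Coxeter groups of rank three and
$G(3,1,2)$ are given in \cite{BMR}. For the symmetric groups,
Arakawa--Kuwabara--M\"oller \cite{AKM} constructed $\W_\Gamma$ from the Hilbert scheme
and proved (a) and (d), and strong generation of the corresponding BRST algebra is
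treated in \cite{He}. Related results on quiver varieties, hypertoric varieties and
gauge theories are in \cite{CSYZ,AFM,ADS}. These higher rank constructions start from
a Hamiltonian reduction. For $G(m,m,r)$ with $m,r\geq3$, the variety $\M_\Gamma$ has
no symplectic resolution \cite{Be}, and the $N=3$ S-fold theories attached to
$m=3,4,6$ \cite{GR,AT} have no known $N=2$ Lagrangian. We know of no earlier
construction of $\W_\Gamma$ for these groups.

We call a reflection group \textit{locally real} if each of its parabolic subgroups of
rank at most two is a Coxeter group. Besides the Coxeter groups, this class contains
\[
G(m,m,r),\quad G_{24},\quad G_{27},\quad G_{29},\quad G_{33},\quad G_{34}
\]
(see \cite[Section 6.4, Appendix C]{OT}). In Part \ref{part1} we take the chiral de Rham
algebra $V_\Gamma$ of the affine space $\h/\Gamma$, which is a $\beta\gamma bc$-system
of rank $r$. Our screening operators $S_i$ are the zero-modes of the one-forms $dx_i$,
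where the $x_i$ are linear coordinates on $\h$.

\begin{theorem}\label{main1}
Let $\Gamma$ be locally real and put $\W_\Gamma=\bigcap_i\ker S_i|_{V_\Gamma}$.
\begin{enumerate}
\item \textbf{(Construction)} The algebra $\W_\Gamma$ is $\frac12\Z_{\geq0}$-graded,
with finite-dimensional weight spaces and weight zero part $\C\vac$. It satisfies
\textup{(a)}.
\item \textbf{(Lifting theorem)} Every homogeneous element of $\C[\h^*]^\Gamma$ is the
symbol of a unique antichiral vector of $\W_\Gamma$, and \textup{(b)} holds.
\end{enumerate}
\end{theorem}

The main difficulty is (2). A non-real group has no invariant quadratic form, so no
$SL_2$ exchanges $\h$ and $\h^*$, and we have no formula for the antichiral vectors.
Such an $SL_2$ does exist for each parabolic subgroup of rank two. We show that these
local symmetries kill the cohomological obstruction to a lift. They play the role of
the minimal parabolic subgroups in \cite{SL}, although no theorem of that paper applies
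here directly. Part \ref{part2} draws the consequences.

\begin{theorem}\label{main2}
Let $\Gamma$ be irreducible and locally real.
\begin{enumerate}
\item The algebra $\W_\Gamma$ is simple, self-dual and strongly finitely generated.
\item Its associated variety $X$ has finitely many symplectic leaves, and there is a
finite bijective Poisson morphism $\M_\Gamma\to X$.
\item For $\Gamma=G(m,m,r)$, $m\geq2$, this morphism is an isomorphism. Hence
Conjecture \ref{conj} holds for $G(m,m,r)$.
\end{enumerate}
\end{theorem}

For the exceptional groups, (2) reduces (d) to the normality of $X$, which we do not
prove. We make no claim about groups that are not locally real.

Several other ideas are borrowed. In rank one our screening operator is that of
\cite{Ad}, and a description by screening operators is proposed in \cite{BMR}. Imposing
one condition for each hyperplane is familiar from quasi-invariants \cite{CV}. Lemma
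\ref{pairing} is an analogue of Harish-Chandra's formula for radial parts (cf.\
\cite{LS}), and Section \ref{slopes} is modelled on the minimal $K$-types of
Moy--Prasad \cite{MP}.

\part{Reduction to rank two}\label{part1}

In this part $\Gamma$ is locally real, but it may be reducible and may have fixed
vectors. Its parabolic subgroups are reflection groups \cite{St}, and they are again
locally real. The letter $H$ always denotes a reflecting hyperplane, with equation
$\alpha_H$ and reflection $s_H$ of order two. Up to a scalar,
$\delta=\prod_H\alpha_H$ is the Jacobian of the basic invariants.

\section{Screening operators and parabolic subgroups}

\subsection{Preliminaries on free fields}
Let
\[
\Omega=\C(\h)[\partial^{n+1}x_i,\ \partial^ny_i,\ \partial^n\psi_i,\
\partial^n\psi_i^*\mid n\geq0,\ 1\leq i\leq r]
\]
be the chiral de Rham complex of $\h$ at the generic point. Here $\psi_i,\psi_i^*$ are
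odd, and
\[
y_i(z)x_j(w)\sim\frac{\delta_{ij}}{z-w},\qquad
\psi_i^*(z)\psi_j(w)\sim\frac{\delta_{ij}}{z-w}.
\]
Monomials in these variables are completely normally ordered. Thus juxtaposition is
supercommutative, and $n$-th products are computed by Wick's theorem. The de Rham
differential $Q=(y\cdot\psi)_{(0)}$ is the odd derivation with $Qx_i=\psi_i$ and
$Q\psi_i^*=y_i$.

We recall the change of coordinates from \cite[Section 3]{MSV}. For algebraically
independent $\beta_1,\dots,\beta_r\in\C[\h]$, put
\[
b_\ell=Q\beta_\ell,\qquad
c_\ell=\sum_i\frac{\partial x_i}{\partial\beta_\ell}\psi_i^*,\qquad
\gamma_\ell=Qc_\ell .
\]
Then $(\beta,\gamma,b,c)$ have the same operator products as $(x,y,\psi,\psi^*)$, and
they generate a $\beta\gamma bc$-system $V$. If $\beta_\ell\in\C[\beta]$ acts by
$\beta_{\ell(-1)}$, then $\Omega=\C(\h)\otimes_{\C[\beta]}V$. We write $f\ast v$ for
the resulting action of $f\in\C(\h)$. The mode $\gamma_{\ell(0)}$ acts as
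$\partial/\partial\beta_\ell$, and
\begin{equation}\label{taylor}
Y(f,z)=\sum_I\frac{1}{I!}\,(\partial_\beta^If)\ast(\beta(z)-\beta_{(-1)})^I .
\end{equation}
If $\cO\subset\C(\h)$ is a local ring of a smooth variety with \'etale coordinates
$\beta$, the vertex subalgebra $\cO\otimes_{\C[\beta]}V$ does not depend on the choice
of $\beta$.

The \textit{screening operators} are $S_i=\psi_{i(0)}=\partial/\partial\psi_i^*$. With
$\chi_i=\partial\psi_i^*$, their common kernel is the vertex subalgebra
\[
\F=\C(\h)\otimes_{\C[x]}P,\qquad
P=P(\h)=\C[\partial^nx_i,\partial^ny_i,\partial^n\psi_i,\partial^n\chi_i\mid n\geq0].
\]
We use four gradings, the last one only on $\F$:
\[
\begin{array}{l|cccccc}
 & x&y&\psi&\psi^*&\chi&\partial\\\hline
\text{level }\lv&0&1&1&0&1&1\\
\text{charge }q&1&-1&0&0&0&0\\
\text{fermion number}&0&0&1&-1&-1&0\\
\text{depth}&0&0&1/2&&1/2&1
\end{array}
\]
On $\C(\h)$ the charge is understood as a $\C^\times$-action. The word
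\textit{homogeneous} refers to the first three gradings. The \textit{weight} is
$\Delta=\lv+q/2$. A monomial of $P$ of depth $\nu$ with $e$ factors has
$\Delta=\nu+e/2$. Hence, in $P$,
\begin{equation}\label{bps}
\Delta\geq|q|/2,\qquad \{\Delta=q/2\}=\C[x],\qquad\{\Delta=-q/2\}=\C[y].
\end{equation}

An upper index denotes depth. The depth never exceeds the level. For $a\in\F^\mu$ and
$a'\in\F^\nu$,
\begin{equation}\label{wick}
\text{the terms of $a_{(n)}a'$ with $j$ contractions lie in $\F^{\mu+\nu-n-1+j}$,}
\end{equation}
and $j\geq1$ when $n\geq0$. The \textit{symbol} of a nonzero vector is its component of
lowest depth. By \eqref{wick}, the symbols of a vertex subalgebra span a
supercommutative algebra. Moreover, the projection $\sigma\colon\F\to\F^0=\C(x)[y]$
kills $C_2(\F)$ and induces a homomorphism of Poisson algebras.

\subsection{The kernel of the screening operators}
\begin{definition}
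Let $V_\Gamma\subset\Omega$ be the $\beta\gamma bc$-system attached to basic invariants
$\beta_\ell$ of degrees $d_\ell$. We put $\W_\Gamma=V_\Gamma\cap\F$ and denote by
$A_\Gamma$ the span of its symbols. In particular $A_\Gamma^0=\sigma(\W_\Gamma)$.
\end{definition}

For the trivial group we get $P$. For a product of groups acting on a direct sum,
\begin{equation}\label{product}
\W_{\Gamma_1\times\Gamma_2}=\W_{\Gamma_1}\otimes\W_{\Gamma_2},\qquad
A_{\Gamma_1\times\Gamma_2}=A_{\Gamma_1}\otimes A_{\Gamma_2}.
\end{equation}

Euler's identity gives $x\cdot\psi^*=\sum d_\ell\beta_\ell c_\ell$, and Wick's theorem
gives $\sum b_\ell c_\ell=\psi\cdot\psi^*+\partial\delta/\delta$. Applying $\partial$
and $Q$ to the first identity, we obtain
\begin{align*}
G&:=x\cdot\chi=\sum_\ell\bigl(d_\ell\,\beta_\ell\partial c_\ell
+(d_\ell-1)\,\partial\beta_\ell\,c_\ell\bigr),\\
J&:=x\cdot y-\partial\delta/\delta=\sum_\ell\bigl(d_\ell\,\beta_\ell\gamma_\ell
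+(d_\ell-1)\,b_\ell c_\ell\bigr).
\end{align*}
So $J$, $G$, $QJ$ and $L=\frac12\partial J-QG$ lie in $\W_\Gamma$. Up to signs they are
the standard $N=2$ generators of $V_\Gamma$ used in \cite{BMR}, for which $\beta_\ell$
and $b_\ell$ have weights $d_\ell/2$ and $(d_\ell+1)/2$. We have $J_{(0)}=q$ and
$L_0=\Delta$, and the central charge is
\[
\sum_\ell\bigl((3d_\ell^2-6d_\ell+2)+(1-3d_\ell^2)\bigr)=-3\sum_\ell(2d_\ell-1).
\]
This is (a). A vector is \textit{chiral} if $\Delta=q/2$ and \textit{antichiral} if
$\Delta=-q/2$. The chiral vectors are those of level zero, so they form
$\C[\beta]=\C[\h]^\Gamma$.

\subsection{Localization}
The algebra $\W_\Gamma$ is the space of global sections of a sheaf on $\h/\Gamma$. We
describe its \'etale stalks. For a prime $\p$ of $\C[\h]$, let $\Gamma_\p$ be the
pointwise stabilizer of its zero set, and let $\cO_\p$ be the localization of
$\C[\h]^{\Gamma_\p}$ at $\p$. The basic invariants of $\Gamma$ and those of $\Gamma_\p$
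are both \'etale coordinates for $\cO_\p$. Put
\[
V_\p=\cO_\p\otimes_{\C[\beta]}V_\Gamma,\qquad\W_\p=V_\p\cap\F,\qquad
P_\p=\C[\h]_\p\otimes_{\C[\h]}P,
\]
and let $A_\p$ be the span of the symbols of $\W_\p$. These objects do not change when
$\Gamma$ is replaced by $\Gamma_\p$. For $\p=(\alpha_H)$ we use the subscript $H$. We
have $\W_\p\subset P_\p[\delta^{-1}]$, and $\W_\p\subset\W_H$ if $\alpha_H\in\p$.

An invariant element of $\Omega$ with poles only along $\delta=0$ has coefficients in
$\C[\beta][\delta^{-2}]$ with respect to a $\C[\beta]$-basis of $V_\Gamma$. It therefore
lies in $V_\Gamma$ if and only if it lies in every $V_H$. In particular,
\begin{equation}\label{hartogs}
\W_\Gamma[\delta^{-2}]=P[\delta^{-1}]^\Gamma,\qquad
\W_\Gamma=P[\delta^{-1}]^\Gamma\cap\bigcap_H\W_H .
\end{equation}

\begin{lemma}\label{basechange}
Let $\Gamma'$ be $\Gamma$ or $\Gamma_\p$. With tensor products over $\C[\h]^{\Gamma'}$,
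\[
\W_\p=\cO_\p\otimes\W_{\Gamma'},\qquad A_\p=\cO_\p\otimes A_{\Gamma'},\qquad
R(\W_\p)=\cO_\p\otimes R(\W_{\Gamma'}).
\]
\end{lemma}
\begin{proof}
We may assume $\Gamma'=\Gamma$. The ring $\cO_\p$ is flat over $\C[\beta]$. Since
$\psi_i=\sum_\ell(\partial x_i/\partial\beta_\ell)b_\ell$, the $S_i$ commute with all
$f\ast$. So $\F$ is a $\Gamma$-stable $\C(\h)$-subspace of $\C(\h)\otimes V_\Gamma$, and
Galois descent gives $\F=\C(\h)\otimes\W_\Gamma$. As $V_\Gamma/\W_\Gamma$ is torsion
free, $\cO_\p\otimes(V_\Gamma/\W_\Gamma)$ embeds in $\Omega/\F$. This proves the first
equality.

By \eqref{taylor},
\begin{equation}\label{compare}
f_{(-1)}v=f\ast v+\sum_{I\neq0}(\partial_\beta^If)\ast Z_Iv .
\end{equation}
Here $Z_I$ is a sum of level-preserving monomials in the modes of $\beta$, each
containing a factor $\beta_{\ell(n)}$ with $n\geq0$ and a factor with $n\leq-2$. By
\eqref{wick}, $Z_I$ strictly raises the depth. Descending induction on $\nu$, at a fixed
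level, gives $f\ast v\equiv fv$ modulo $\F^{>\nu}$ for $v\in\F^{\geq\nu}$. The
multiplication map $\cO_\p\otimes A_\Gamma\to\F$ is injective, because
$A_\Gamma\subset\F^\Gamma$. The second equality follows. It also follows that $\W_\p$ is
spanned by the $f_{(-1)}w$ with $f\in\cO_\p$ and $w\in\W_\Gamma$.

Put $B=\cO_\p\otimes C_2(\W_\Gamma)$. By \eqref{compare}, $f\ast v\equiv f_{(-1)}v$
modulo $C_2(\W_\p)$, so $B\subset C_2(\W_\p)$. Conversely, consider the vectors $a$ such
that $a_{(-1)}B\subset B$ and $a_{(n)}\W_\p\subset B$ for all $n\leq-2$. They form a
subspace closed under $(-1)$-st products. It contains $\cO_\p$ by \eqref{taylor}. It also
contains $\W_\Gamma$. Indeed, the Leibniz rule expresses
$a_{(n)}(f\ast w)-f\ast a_{(n)}w$ through iterated commutators of $a_{(n)}$ with the
$\beta_{\ell(-1)}$, and these are combinations of modes $a'_{(n')}$ with
$a'\in\W_\Gamma$ and $n'<n$. Hence the subspace is $\W_\p$, and $C_2(\W_\p)=B$.
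\end{proof}

\subsection{Rank one and rank two}
Suppose for the moment that $\Gamma$ is a Coxeter group. Write $\h=\h'\oplus\h^\Gamma$,
choose orthonormal coordinates $x_1,\dots,x_k$ on $\h'$, and use them to identify $\h'$
with its dual. The derivations
\begin{equation}\label{sl2}
\sum_{i\leq k,\ n}\partial^ny_i\,\frac{\partial}{\partial(\partial^nx_i)},\qquad
\sum_{i\leq k,\ n}\partial^nx_i\,\frac{\partial}{\partial(\partial^ny_i)}
\end{equation}
generate an action of $SL_2$ on $P$. Its Weyl element $\tau$ exchanges $\partial^nx_i$
and $\partial^ny_i$ up to sign, for $i\leq k$.

\begin{lemma}\label{real}
If $\Gamma$ is a Coxeter group, then $\W_\Gamma$ contains $e=\frac12\sum_{i\leq k}x_i^2$
and
\[
\bar e=\frac12\sum_{i\leq k}y_i^2-\sum_H\frac{\alpha_H(\partial y)}{\alpha_H(x)}
+\sum_H\frac{\alpha_H(\psi)\alpha_H(\chi)}{\alpha_H(x)^2}.
\]
Moreover, $A_\Gamma$ is stable under the derivations \eqref{sl2}.
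\end{lemma}
\begin{proof}
We have $\bar e\in\F$ and $\bar e=Q\Xi$, where
$\Xi=\frac12\sum_{i\leq k}y_i\psi_i^*-\sum_H\alpha_H(\chi)/\alpha_H(x)$. So it suffices
to show that $\Xi\in V_H$ for each $H$. We may assume $\alpha_H=x_1$ and use the
coordinates $\beta=x_1^2/2,x_2,\dots,x_r$. The sum over the other hyperplanes is
$s_H$-invariant and regular along $H$. Hence it equals
$u_1x_1\chi_1+\sum_{i>1}u_i\chi_i$ with $u_i\in\cO_H$, and it lies in $V_H$ because
$x_1\chi_1=2\beta\partial c+\partial\beta\,c$. Dropping the index $1$, we have
$c=\psi^*/x$ and $\gamma=y/x-\psi\psi^*/x^2$, and Wick's theorem gives
\[
\beta_{(-1)}\gamma=\frac{xy}{2}-\frac{\psi\psi^*}{2}-\frac{\partial x}{x},\qquad
c_{(-1)}\beta_{(-1)}\gamma=\frac{y\psi^*}{2}+\frac{\chi}{2x}
-\frac{3\,\partial x\,\psi^*}{2x^2}.
\]
Thus $\frac12y\psi^*-\chi/x=c_{(-1)}\beta_{(-1)}\gamma-\frac32\partial c\in V_H$, as
required. By \eqref{wick}, $\bar e_{(0)}$ and $-e_{(0)}$ act on symbols by \eqref{sl2}.
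\end{proof}

Write $\W_\pm$ and $A_\pm$ for the group $\{\pm1\}$ acting on $\C$. Here the screening
operator is the residue of $(2\beta)^{-1/2}b$. By \cite[Corollary 6.2]{Ad}, its kernel
$\W_\pm$ is the simple small $N=4$ algebra of central charge $-9$. We only use that its
weight spaces are finite-dimensional. We return to a general $\Gamma$.

\begin{lemma}\label{rankone}
We have $A_\Gamma\subset P^\Gamma$, $A_H\subset P_H$ and $\C[x,y]^{s_H}\subset A_H$. If
$C=P(\C)^{\{\pm1\}}/A_\pm$, then
\begin{equation}\label{coker}
P_H^{s_H}/A_H=\C(H)\otimes_{\C[H]}\bigl(C\otimes P(H)\bigr).
\end{equation}
In particular $P\cap A_H=A_{\langle s_H\rangle}$.
\end{lemma}
\begin{proof}
On $\W_\pm$ the operator $\bar e_{(0)}$ preserves the weight and lowers the charge, so it
is locally nilpotent. But if a symbol has a pole at $x=0$, the first derivation in
\eqref{sl2} raises the order of the pole by exactly one. Hence $A_\pm$ consists of
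polynomials. It contains $x^2$, $xy$ and $y^2$. By \eqref{hartogs}, $x^2$ is locally
nilpotent on $C$.

Now split $\h$ into $H$ and the $(-1)$-eigenline of $s_H$. By \eqref{product},
$A_{\langle s_H\rangle}=A_\pm\otimes P(H)$. Localizing with Lemma \ref{basechange} gives
the assertions about $A_H$. The last one holds because $C\otimes P(H)$ is free over
$\C[H]$. Finally, $A_\Gamma\subset P[\delta^{-1}]\cap\bigcap_HP_H=P$.
\end{proof}

Since $A_\Gamma\subset P$, Theorem \ref{main1}(1) is proved. For a group of rank two, a
symbol that lifts along each hyperplane need not obviously lift. The next lemma shows
that it does so after multiplication by a polynomial in $y$.

\begin{lemma}\label{ranktwo}
Suppose that $\Gamma_\p$ has rank one or two. Put $\omega=1$ in the first case. In the
second case put $\omega=\sigma(\bar e)\in\C[y]$, where $\bar e\in\W_{\Gamma_\p}$ is as in
Lemma \ref{real}. If $t\in P_\p[\delta^{-1}]$ lies in $A_H$ for all $H$ with
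$\alpha_H\in\p$, then $\omega^Kt\in A_\p$ for some $K$.
\end{lemma}
\begin{proof}
We may assume $\Gamma=\Gamma_\p$. The element $t$ is invariant and lies in $P_\p$. After
multiplying by a unit of $\cO_\p$, we may assume
$t\in\tilde A:=\bigcap_HA_{\langle s_H\rangle}$, by Lemma \ref{rankone}. This settles
rank one.

In rank two, the stabilizer of a point $p\notin\h^\Gamma$ has order at most two, so
$t\in A_p=\cO_p\otimes A_\Gamma$. By faithful flatness, the class of $t$ in the
$\C[\h]^\Gamma$-module $\tilde A/A_\Gamma$ is supported on the image of $\h^\Gamma$. Thus
multiplication by $e$ is locally nilpotent on $\tilde A/A_\Gamma$. Both $A_\Gamma$ and
every $A_{\langle s_H\rangle}=A_\pm\otimes P(H)$ are $SL_2$-stable, by Lemma \ref{real}.
Hence multiplication by $\tau(e)=\omega$ is locally nilpotent as well.
\end{proof}

\subsection{Lifting theorem}
Let $\nu\in\frac12\Z_{>0}$. We call $v\in P[\delta^{-1}]^\Gamma$
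\textit{$\nu$-admissible} if $v\in\W_H+\F^{\geq\nu}$ for every $H$. The depth $\nu$
component of the second summand is then a well-defined class $v_H\in\F^\nu/A_H^\nu$, the
\textit{defect} of $v$ at $H$. We use three facts.
\begin{itemize}
\item Every element of $\C[x,y]^\Gamma$ is $\frac12$-admissible, by Lemma \ref{rankone}.
\item If all the defects vanish, then $v$ is $(\nu+\frac12)$-admissible.
\item If $v$ is homogeneous and $\nu$-admissible with $\nu>\lv(v)$, then
$v\in\W_\Gamma$, by \eqref{hartogs}.
\end{itemize}
So, to prove that a homogeneous $g\in\C[x,y]^\Gamma$ lies in $A^0_\Gamma$, it suffices to
remove its defects one depth at a time by homogeneous corrections.

\begin{lemma}\label{lifting}
Let $v$ be $\nu$-admissible. There is $w\in P^\nu[\delta^{-1}]^\Gamma$ such that every
defect of $v-w$ is represented by a polynomial $t_H\in P^\nu$.

Suppose moreover that $v$ is homogeneous, and that it is an eigenvector of a finite group
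$\tilde\Gamma\subset GL(\h)$ containing $\Gamma$ as a normal subgroup. Then $w$ and $t_H$
can be taken homogeneous of the same degrees as $v$, and with the same eigenvalues under
$\tilde\Gamma$ and under the stabilizer of $H$, respectively.
\end{lemma}
\begin{proof}
\textit{Step 1: codimension two.} Let $\p$ be a prime of height two containing some
$\alpha_H$. In this step $H$ runs over the hyperplanes with $\alpha_H\in\p$. Take $\omega$
and $\bar e$ as in Lemma \ref{ranktwo}, with $\bar e=\vac$ in rank one. We claim that for
some $K$ there is a $\Gamma_\p$-invariant $w_\p\in P^\nu_\p[\delta^{-1}]$ with
\begin{equation}\label{local}
\omega^Kv_H\equiv w_\p\pmod{A_H}\quad\text{for all these $H$.}
\end{equation}

Suppose that $\bar e_{(-1)}^Kv=a+a'$ with $a\in\W_\p$ and $a'\in\F^{\geq\mu}$. This holds
trivially for $\mu=0$. Let $t$ be the depth $\mu$ component of $a'$. Since $\bar e$ and
$a$ lie in $\W_H$, we have $a'\in\W_H+\F^{\geq\nu}$. If $\mu<\nu$, it follows that
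$t\in A_H$, and so $\omega^{K'}t\in A_\p$ for some $K'$ by Lemma \ref{ranktwo}. Apply
$\bar e_{(-1)}^{K'}$ and move a lift of $\omega^{K'}t$ into the first summand. This gives a
decomposition with $\mu+\frac12$ in place of $\mu$. When $\mu=\nu$, we take $w_\p=t$.

\textit{Step 2: poles.} We use the exactness of the Cousin complex of the regular ring
$\C[\h]$ \cite[Chapter IV]{Ha}:
\[
0\to\C[\h]\to\C(\h)\to
\bigoplus_{\operatorname{ht}\mathfrak q=1}\C(\h)/\C[\h]_{\mathfrak q}\to
\bigoplus_{\operatorname{ht}\p=2}H^2_\p(\C[\h]_\p).
\]
Tensor it over $\C[\h]$ with the free module $P^\nu$. The classes of the $v_H$ modulo
$P_H$, together with zero at the other primes $\mathfrak q$, form an element of the third
term. By \eqref{local}, its image in $H^2_\p(\C[\h]_\p)\otimes P^\nu$ is killed by
$\omega^K$. This group is a free $\C[y]$-module, so the image is zero. Hence there is
$w\in P^\nu[\delta^{-1}]$, unique modulo $P^\nu$, with $w\equiv v_H$ modulo $P_H$ for all
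$H$.

The defects are canonical. So we may project $w$ to the eigenspace containing $v$, for
$\Gamma$ or for $\tilde\Gamma$ and the gradings. Replace $v$ by $v-w$. Now
$v_H\in P_H^{s_H}/A_H$.

\textit{Step 3: regularity along $H$.} Fix $H$, and let $\p\ni\alpha_H$ have height two.
Apply Step 1 to the new $v$. The element $w_\p$ has no pole along any hyperplane through
$\p$, so it lies in $P_\p$. By \eqref{coker}, $\omega^K$ kills the image of $v_H$ in
\[
\bigl(\C(H)/\C[H]_\p\bigr)\otimes_{\C[H]}\bigl(C\otimes P(H)\bigr).
\]
Multiplication by $\omega$ is injective on this space. Indeed, either $\omega=1$, or
$2\omega=y_1^2+y_2^2$, where $y_1$ is normal to $H$ and $y_2$ is one of the free variables
of $P(H)$. So $v_H$ is regular along every divisor of $H$. It therefore lies in
$C\otimes P(H)$, that is, it has a polynomial representative. Projecting this
representative to the appropriate eigenspace gives $t_H$.
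\end{proof}

Let us deduce Theorem \ref{main1}(2). Start from a homogeneous $g\in\C[y]^\Gamma$ and apply
Lemma \ref{lifting} for $\nu=\frac12,1,\dots$. Each $t_H$ is an antichiral polynomial of
positive depth, so it vanishes by \eqref{bps}. We arrive at an antichiral vector
\[
\overline W_g\in\W_\Gamma,\qquad\sigma(\overline W_g)=g .
\]
By Lemma \ref{rankone} and \eqref{bps}, the symbol of any nonzero antichiral vector lies in
$\C[y]^\Gamma$. Hence $\sigma$ maps the antichiral ring isomorphically onto
$\C[y]^\Gamma=\C[\h^*]^\Gamma$. \qed

\part{Application to the Bonetti--Meneghelli--Rastelli conjecture}\label{part2}

From now on $\Gamma$ is nontrivial, irreducible and locally real, unless stated otherwise.
We write $\W=\W_\Gamma$, $R=R(\W)$ and $A^0=\sigma(\W)\subset\C[\M_\Gamma]$.

\section{Main results I}

By \eqref{hartogs}, for $K$ large $\W$ contains the level one vectors
\[
\xi_\ell=\delta^{2K}\ast\sum_i\frac{\partial x_i}{\partial\beta_\ell}y_i,\qquad
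\eta_\ell=\delta^{2K}\sum_i\frac{\partial x_i}{\partial\beta_\ell}\chi_i .
\]
In terms of the generators of $V_\Gamma$ they have the form
\begin{equation}\label{fields}
\xi_\ell=\delta^{2K}\gamma_\ell+\sum u_{jk}b_jc_k+\sum u_j\partial\beta_j,\qquad
\eta_\ell=\delta^{2K}\partial c_\ell+\sum u'_{jk}\partial\beta_j\,c_k,
\end{equation}
with coefficients in $\C[\beta]$. For $\xi_\ell$ this follows from the gradings and from
$\xi_{\ell(0)}\beta_j=\delta_{\ell j}\delta^{2K}$. For $\eta_\ell$ it follows by
differentiating $\psi_i^*=\sum_k(\partial\beta_k/\partial x_i)c_k$.

\subsection{Simplicity and self-duality}
Choose the $x_i$ orthonormal for an invariant Hermitian form. For $u\in\C[x]^\Gamma$, put
$u^*(y)=\overline{u(\bar y)}\in\C[y]^\Gamma$.

\begin{lemma}\label{pairing}
If $u\in\C[x]^\Gamma$ is nonzero and homogeneous of degree $d$, then
$(\overline W_{u^*})_{(d-1)}u$ is a nonzero multiple of $\vac$.
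\end{lemma}
\begin{proof}
The mode $o=(\overline W_{u^*})_{(d-1)}$ preserves the level. On $\C(\h)$ it is a
differential operator of order $d$ and degree $-d$, with principal symbol $u^*$. It
preserves $\C[\beta]$. It also preserves the subspace of $V_\Gamma$ of level $0$ and fermion
number $-r$, which is
\[
\C[\beta]c_1\cdots c_r=\delta^{-1}\C[\beta]\psi_1^*\cdots\psi_r^* .
\]
Since $o$ commutes with $S_1\cdots S_r$, it preserves $\delta^{-1}\C[\beta]$.

Thus both $o$ and $D=\delta o\delta^{-1}$ are differential operators on $\h/\Gamma$, and so
they preserve each $\cO_H$. Therefore $D$ preserves $\cO_H\oplus\delta\cO_H$, which is the
local ring of $\h$ at $H$. Hence $D$ has polynomial coefficients, and its order and degree
force $D=u^*(\partial/\partial x)$. The scalar $c=o(u)$ satisfies
$u^*(\partial/\partial x)(\delta u)=c\,\delta$. Pair this with $\delta$ in the positive
definite form on $\C[x]$ for which $\partial/\partial x_i$ is adjoint to $x_i$. We get
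$\|\delta u\|^2=c\|\delta\|^2$.
\end{proof}

\begin{theorem}\label{simple}
The algebra $\W$ is simple and self-dual.
\end{theorem}
\begin{proof}
A nonzero ideal is graded by weight and charge. Take a nonzero vector $v$ in it, of
definite weight and charge and of minimal level. It is killed by $\beta_{\ell(n)}$ for
$n\geq0$, and by $b_{\ell(n)}$, $\xi_{\ell(n)}$, $\eta_{\ell(n)}$ for $n\geq1$. By
\eqref{wick}, the symbol $t$ of $v$ is killed by the single contraction parts of the same
modes of the symbols of these vectors.

Suppose that $t$ involves some $\partial^ny_i$, with $n$ maximal. Then $\beta_{\ell(n)}$
gives
\[
\sum_i\frac{\partial\beta_\ell}{\partial x_i}\,
\frac{\partial t}{\partial(\partial^ny_i)}=0\qquad\text{for all }\ell,
\]
which is impossible because the Jacobian is nonzero. In the same way, and in this order,
$b_{\ell(n+1)}$ excludes $\partial^n\chi_i$, then $\xi_{\ell(n)}$ excludes $\partial^nx_i$
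for $n\geq1$, and then $\eta_{\ell(n+1)}$ excludes $\partial^n\psi_i$. So $v$ has level
zero, and the ideal contains $\vac$ by Lemma \ref{pairing}.

By Lemma \ref{rankone} and Schur's lemma, $J$ spans the vectors of weight one, charge zero
and fermion number zero. Since $L_1J=0$, the operator $L_1$ kills all vectors of weight one.
So the projection to $\C\vac$ is a vacuum-like vector in the contragredient module $\W'$. As
in \cite{Li}, it defines a nonzero homomorphism $\W\to\W'$. This is injective by simplicity
and bijective by dimension.
\end{proof}

The resulting nondegenerate form satisfies \cite[Section 5.2]{FHL}
\[
\langle a_{(n)}v,w\rangle=\epsilon\sum_{j\geq0}\frac1{j!}
\langle v,(L_1^ja)_{(2\Delta_a-n-j-2)}w\rangle,
\]
where $\epsilon$ is a fourth root of unity depending on $\Delta_a$ and on the parities of $a$
and $v$. Consequently, if $v$ is orthogonal to $C_2(\W)$, then
\begin{equation}\label{adjoint}
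a_{(n)}v=0\quad(n\geq2\Delta_a),\qquad
\langle a_{(2\Delta_a-1)}v,w\rangle=\epsilon\langle v,a_{(-1)}w\rangle .
\end{equation}

\subsection{Strong finite generation}
We read \eqref{adjoint} as a system of differential equations. Let
$E=\C[s_1,s_2,\dots;p_1,\dots,p_N]$ be a polynomial superalgebra, and put
$t_j=\partial/\partial p_j$. By an \textit{operator of order at most $k$} we mean a possibly
infinite sum
\[
\sum_{|I|+|I'|\leq k}u_{I,I'}\,p^{I'}\partial_s^I,\qquad u_{I,I'}\in\C[s,t].
\]
Such a sum is finite on each element of $E$.

\begin{lemma}\label{noether}
Let $v_1,v_2,\ldots\in E$ be an infinite sequence. Assume that for every $i>i_0$ all the
$v_j$ are killed by an operator $\partial_{s_i}+T_i$, where $T_i$ has order at most one and
its first order coefficients have no constant term. Then there are no operators $D_i$ of
finite order with $D_iv_j=\delta_{ij}$ for all $i,j$.
\end{lemma}
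\begin{proof}
Put $E_0=\C[[s_1,\dots,s_{i_0}]][p]$, and let $\rho\colon E\to E_0$ set $s_i=0$ for $i>i_0$.
Let $B=\C[[s_1,\dots,s_{i_0},t]]$, with maximal ideal $\mathfrak m$. The ring $\mathcal D$
generated by $B$, the $p_j$ and the $\partial_{s_i}$ with $i\leq i_0$ acts on $E_0$. It is
left Noetherian, since its associated graded ring is a polynomial superalgebra over $B$ in
finitely many variables. Its part $\mathcal D_k$ of order at most $k$ is a finite $B$-module.

We claim that for each operator $D$ of order at most $k$ there is $D'\in\mathcal D_k$ with
$\rho Dv_j=D'\rho v_j$ for all $j$. First fix $n$, and let $U$ be the span of
$v_1,\dots,v_n$. Let $\mathcal N_k\subset\operatorname{Hom}(U,E_0)$ be the $B$-span of the
maps $p^{I'}\rho\,\partial_s^I$ with $|I|+|I'|\leq k$. Only finitely many of these are
nonzero on $U$, and $\rho D|_U\in\mathcal N_k$. If $I$ involves some $i>i_0$, we may replace
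a rightmost factor $\partial_{s_i}$ by $-T_i$. This shows that the generator lies in
$\mathfrak m\mathcal N_k+\mathcal N_{k-1}$. Nakayama's lemma and induction on $k$ give
$\mathcal N_k=\mathcal D_k\rho|_U$.

So the $D'\in\mathcal D_k$ that work for $v_1,\dots,v_n$ form a nonempty coset of a
$B$-submodule. These cosets decrease with $n$. They have a common point, because a finite
module over a complete Noetherian local ring is linearly compact (apply this to the even part
of $B$). This proves the claim.

If the $D_i$ existed, we would have $D_i'\rho v_j=\delta_{ij}$. As $\mathcal D$ is
Noetherian, $D'_{n+1}\in\sum_{i\leq n}\mathcal DD_i'$ for some $n$. Applying this to
$\rho v_{n+1}$ gives $1=0$.
\end{proof}

\begin{theorem}\label{fg}
The algebra $\W$ is strongly finitely generated.
\end{theorem}
\begin{proof}
Let $\W_+$ be the part of positive weight, and put
$C_1=C_2(\W)+(\W_+)_{(-1)}\W_+$. Any graded complement of $C_1$ in $\W_+$ strongly generates
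$\W$. Suppose that such a complement has an infinite homogeneous basis $a_1,a_2,\dots$. Let
$v_j\in\W_+$ be the dual vectors orthogonal to $C_1$. By \eqref{adjoint}, a nonzero multiple
$D_i$ of $(a_i)_{(2\Delta_{a_i}-1)}$ satisfies $D_iv_j=\delta_{ij}\vac$.

Regard $V_\Gamma$ as the polynomial superalgebra in the negative modes of $\beta,b,\gamma,c$.
Let $s_1,s_2,\dots$ be those of $\beta$ and $b$, with the $\beta_{\ell(-1)}$ shifted by
constants so that $\delta^2\neq0$ at $s=0$. By \eqref{adjoint} for $a=\beta_\ell$ and
$a=b_\ell$, the $v_j$ together involve only finitely many negative modes $p_1,\dots,p_N$ of
$\gamma$ and $c$. So they lie in $E=\C[s;p]$.

Let $\pi\colon V_\Gamma\to E$ set the other variables to zero. Suppose that each monomial of
$a$ has at most $k$ factors among $\gamma$, $c$ and their derivatives. Then the normally
ordered expansion shows that $\pi a_{(n)}|_E$ is an operator of order at most $k$.

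For $n$ large, $\xi_{\ell(n)}$ and $\eta_{\ell(n+1)}$ kill all the $v_j$, by \eqref{adjoint}.
By \eqref{fields} they give operators of order one. At $s=t=0$, their first order parts are
nonzero multiples of $\gamma_{\ell(n)}$ and $c_{\ell(n)}$, and these account for all but
finitely many $\partial_{s_i}$. The operators $\pi D_i$ now contradict Lemma \ref{noether}.
\end{proof}

This completes the proof of Theorem \ref{main2}(1).

\section{Main results II}

By Theorem \ref{fg}, $R$ is finitely generated. By Theorem \ref{main1}, $A^0$ contains
$\C[x]^\Gamma\otimes\C[y]^\Gamma$, so $\M_\Gamma\to\operatorname{Spec}A^0$ is finite and
surjective. We first show that $R_{\mathrm{red}}=A^0$, and then determine $A^0$.

\subsection{Filtrations of modules}\label{slopes}
Fix finitely many homogeneous strong generators of $\W$, such that those of level zero are the
$\beta_\ell$. For real numbers $\lambda>1$ and $\kappa$, define the
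\textit{$(\lambda,\kappa)$-degree} of a mode by
\[
\deg a_{(n)}=n+1-\lambda\lv(a)-\kappa\,q(a).
\]
For a weak $\W$-module $N$, let $N(\lambda,\kappa)$ consist of the vectors killed by every
product of modes of positive total degree. Let $a^\circ$ be the mode of $a$ of degree zero, or
$0$ if there is none.

\begin{lemma}\label{top}
A vector killed by all modes of positive degree of the strong generators lies in
$N(\lambda,\kappa)$. The map $a\mapsto a^\circ$ makes $N(\lambda,\kappa)$ an $R$-module.
\end{lemma}
\begin{proof}
We use three rules.
\begin{itemize}
\item The commutator formula raises the total degree by at least $\lambda-1$, and lowers the
total weight of the fields involved.
\item A mode of $\partial a$ is a multiple of a mode of $a$ whose degree is larger by
$\lambda-1$.
\item A mode of $a_{(-1)}a'$ is a sum of products of a mode of $a$ and a mode of $a'$, with the
same total degree.
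\end{itemize}
Given a product of positive degree, expand it into modes of the generators. Each term has a
factor of positive degree, which we move to the right. The commutators are handled by induction
on the total weight. This proves the first assertion.

The $a^\circ$ preserve $N(\lambda,\kappa)$. On this space they supercommute by the first rule,
and $(\partial a)^\circ=0$ by the second. A product of two modes of opposite nonzero degrees acts
by zero, in either order. So the third rule gives $(a_{(-1)}a')^\circ=a^\circ a'^\circ$.
\end{proof}

\begin{lemma}\label{module}
Let $a\in\W$ be homogeneous, and assume that its image in $R$ is not nilpotent. There is a nonzero
weak module $N$ with the following properties.
\begin{enumerate}
\item For homogeneous $a'$ and $n\geq2\Delta_{a'}$, the mode $a'_{(n)}$ is locally nilpotent.
\item For some $c\neq0$, the operator $a_{(2\Delta_a-1)}-c$ is locally nilpotent.
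\item Some mode of $\beta_1$ is not locally nilpotent.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a character $\phi\colon R\to\C$ with $\phi(a)\neq0$. By self-duality
$\phi=\langle v,\cdot\rangle$ for some $v$ in the product of the weight spaces of $\W$. By
\eqref{adjoint}, $v$ is killed by all modes of positive $(2,1)$-degree, and
$a_{(2\Delta_a-1)}v=cv$ with $c\neq0$. Let $N$ be spanned by the vectors $Tv$, where $T$ is a
product of modes. By the commutator formula, each vector of $N$ is killed by all sufficiently high
modes of a given field. The Borcherds identity holds componentwise. So $N$ is a weak module, and
$v\in N(2,1)$.

For $j$ large, $(a'_{(n)})^jT$ has positive degree, which gives (1). Likewise
$(a^\circ-c)^jTv=((\operatorname{ad}a^\circ)^jT)v$ vanishes for $j$ large, which gives (2).

Suppose that (3) fails. Put $u=\beta_1^n$ and $d=nd_1$. The modes of $\beta_1$ commute, and
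$\beta_{1(j)}v=0$ for $j\geq d_1$. So there is a bound, independent of $n$, for the number of
factors $\beta_{1(j)}$ with $j\geq-d_1-1$ in a monomial that does not kill $v$. Each other factor
of $Y(u,z)=\beta_1(z)^n$ contributes at least $z^{d_1+1}$. Hence
$Y(u,z)v\in z^{d+1}N[[z]]$ for $n$ large.

Let $\overline W=\overline W_{u^*}$, which has weight $d/2$ and level $d$. For $j\geq d$, the mode
$\overline W_{(j)}$ kills both $v$ and $u$. The commutator formula and Lemma \ref{pairing} give
\[
\operatorname{Res}_w\,w^d(w-z)^{d-1}Y(\overline W,w)Y(u,z)v=c'z^dv,\qquad c'\neq0 .
\]
The left side lies in $z^{d+1}N[[z]]$, a contradiction.
\end{proof}

\subsection{The associated variety}
\begin{theorem}\label{nil}
The kernel $I$ of $\sigma\colon R\to A^0$ is the nilradical of $R$.
\end{theorem}
\begin{proof}
The statement is clear for the trivial group, and it is compatible with \eqref{product}. By
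induction on the rank, it holds for the stabilizer of every point $p\neq0$. By Lemma
\ref{basechange} it then holds for $\W_p$, and the elements of $I$ are nilpotent in
$\cO_p\otimes R$. By faithful flatness,
\begin{equation}\label{offzero}
\text{$\beta_\ell I$ consists of nilpotent elements, for every $\ell$.}
\end{equation}

Let $\mathfrak a\subset R$ be the ideal generated by the elements of charge zero and positive
weight. We claim that
\begin{equation}\label{radical}
\beta_\ell a'\in\sqrt{\mathfrak a}\quad\text{for every homogeneous $a'$ of positive level.}
\end{equation}
Indeed, by \eqref{offzero}, a character of $R$ that is nonzero on $\beta_\ell$ comes from a point
$(x,y)$ of $\M_\Gamma$. If it kills $\mathfrak a$, it kills
$\beta_\ell^{\deg g}\overline W_g^{\,d_\ell}$ for all $g$ of positive degree, so $y=0$. Then it
kills $a'$, because $\sigma(a')$ has degree $\lv(a')$ in $y$.

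Suppose that $I$ is not contained in some minimal prime $\mathfrak q$. By \eqref{offzero},
$\mathfrak q$ contains all the $\beta_\ell$. We find a homogeneous $a\in I\setminus\mathfrak q$ of
charge zero. Minimal primes are stable under even derivations. So if $J\in\mathfrak q$, then
$q(a)a=\{J,a\}\in\mathfrak q$ for every even homogeneous $a$, and any homogeneous
$a\in I\setminus\mathfrak q$ will do. If $J\notin\mathfrak q$, note that $\sigma(J)=x\cdot y$
vanishes on $x=0$. So $I$ contains a homogeneous element $a=J^K-\sum_\ell\beta_\ell a_\ell$, and
$a\notin\mathfrak q$.

Take $N$ as in Lemma \ref{module} for this $a$. Among the modes $\beta_{\ell(n)}$ that are not
locally nilpotent on $N$, choose $t=\beta_{\ell(n)}$ with $\kappa=(n+1)/d_\ell$ maximal. This is
possible by (1) and (3) of that lemma. The operator $\operatorname{ad}t$ is nilpotent on each mode,
since it lowers the level of the field. Hence the vectors killed by a power of $t$ form a proper
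submodule. Passing to the quotient, we may assume that $t$ is injective.

The modes of the $\beta_j$ of positive $(\lambda,\kappa)$-degree do not depend on $\lambda$. They
commute, they are locally nilpotent, and all but finitely many kill a given vector. So they have a
common nonzero kernel vector. By Lemma \ref{top}, $N(\lambda,\kappa)\neq0$ for $\lambda$ large. Let
$\lambda\geq2$ be minimal with this property. The minimum exists because $N(\lambda,\kappa)$ depends
only on the integer parts of $\lambda\lv(a')+\kappa q(a')$ for the finitely many generators $a'$. On
this space, $\beta_\ell\in R$ acts by the injective operator $t$.

Suppose $\lambda>2$. By Lemma \ref{module}(1), the generators of $\mathfrak a$ act locally
nilpotently on $N(\lambda,\kappa)$. By \eqref{radical}, so does every strong generator of positive
level. A common kernel vector of these supercommuting operators lies in
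$N(\lambda-\varepsilon,\kappa)$ for small $\varepsilon>0$, contrary to minimality.

Hence $\lambda=2$. Since $q(a)=0$, the element $a$ acts on $N(2,\kappa)$ by $a_{(2\Delta_a-1)}$. By
\eqref{offzero} and the injectivity of $t$, it acts nilpotently. This contradicts Lemma
\ref{module}(2).
\end{proof}

Let us prove Theorem \ref{main2}(2). We now know that $X=\operatorname{Spec}A^0$. For
$f\in\C[x]^\Gamma$ and $g\in\C[y]^\Gamma$, the Hamiltonian flows
\[
(x,y)\mapsto(x,y+df(x)),\qquad(x,y)\mapsto(x+dg(y),y)
\]
preserve $A^0$, since they are exponentials of locally nilpotent Poisson brackets. The vectors
$df(x)$ fill out $(\h^*)^{\Gamma_x}$, and the pointwise stabilizer of this space is $\Gamma_x$.

Two points with the same image in $X$ have representatives $(x,y)$ and $(x,y')$. For each
$\zeta\in(\h^*)^{\Gamma_x}$, the invariants take equal values at $y+\zeta$ and $y'+\zeta$. So
$y+\zeta=w(y'+\zeta)$ for some $w\in\Gamma$. As $\Gamma$ is finite, one $w$ works for all $\zeta$.
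Then $w\in\Gamma_x$ and $y=wy'$. Thus $\M_\Gamma\to X$ is bijective.

Let $(x,y)$ have stabilizer $\Gamma'$. A generic flow of the first kind makes $\Gamma_y=\Gamma'$. A
flow of the second kind then moves $x$ to a prescribed point with stabilizer $\Gamma'$, and a third
flow moves $y$ to $0$. So the Hamiltonian flows have finitely many orbits on $X$, and $X$ has
finitely many symplectic leaves. \qed

\subsection{The groups $G(m,m,r)$}
The $N=2$ symmetry gives $A^0$ an operation finer than the Poisson bracket.

\begin{lemma}\label{half}
If $f,g\in A^0$, then $f\circ g:=\sum_i\partial_{x_i}f\,\partial_{y_i}g$ lies in $A^0$.
\end{lemma}
\begin{proof}
Choose $\hat f,\hat g\in\W$ with images $f,g$ under $\sigma$. The vector $U=G_{(0)}Q\hat f\in\W$ lies
in $\F^{\geq1}$. Its component of depth one is
\[
-\sum_i\partial_{x_i}f\;\partial x_i-\sum_{i,j}\partial_{x_i}\partial_{y_j}f\;\chi_j\psi_i .
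\]
By \eqref{wick}, $\sigma(\hat g_{(1)}U)$ comes from the single contractions of $g$ with this
component that have a double pole. Hence it equals $-f\circ g$.
\end{proof}

Now let $\Gamma=G(m,m,r)$ with $m,r\geq2$, so that $\delta=\prod_{i<j}(x_i^m-x_j^m)$. For
$0\leq k<m$, let $B_k\subset\C[x,y]$ be spanned by the two-variable monomials $x^ay^b$ with
$a-b\equiv k\pmod m$. Then
\begin{equation}\label{invariants}
\C[\M_\Gamma]=\bigoplus_{k=0}^{m-1}\operatorname{Sym}^r(B_k).
\end{equation}
For $\theta\in B_0$, put $[\theta]=\sum_i\theta(x_i,y_i)$. For $0<k<m$ and $0\leq j\leq r$, put
\[
E_{k,j}=\sum_{|S|=j}\ \prod_{i\notin S}x_i^k\prod_{i\in S}y_i^{m-k}.
\]
We lift $[x^2y^2]$ and the $E_{k,j}$ by means of Lemma \ref{lifting}. Lemma \ref{half} will then
supply all other invariants.

\begin{lemma}\label{p22}
We have $[x^2y^2]\in A^0$.
\end{lemma}
\begin{proof}
For $r=2$, use $[x^2y^2]=[xy]^2-2(x_1x_2)(y_1y_2)$. Let $r\geq3$, so that $\Gamma$ is transitive on
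the hyperplanes. In Lemma \ref{lifting}, $t_H$ has weight two, charge zero, fermion number zero and
positive depth. So it vanishes unless $\nu=1$, and then it is an $s_H$-invariant combination of the
$y_i\partial x_j$, $x_i\partial y_j$ and $\psi_i\chi_j$.

Modulo $P(H)\subset A_H$, only the three monomials in the variables normal to $H$ remain. The space
$A_\pm$ contains $\partial(xy)$ and $x\partial y+\psi\chi$, the symbols of $\partial J$ and $QG$. So
the defect at $H$ is represented by a multiple of the invariant $\psi\cdot\chi$. By transitivity, the
same multiple serves for all $H$. Subtracting it removes the defects.
\end{proof}

\begin{lemma}\label{Ekj}
We have $E_{k,j}\in A^0$.
\end{lemma}
\begin{proof}
The cases $j=0$ and $j=r$ follow from Theorem \ref{main1}. For $r=2$, the element
\[
E'=x_1^ky_2^{m-k}+x_2^ky_1^{m-k}
\]
is obtained, up to a scalar, from $x_1^m+x_2^m$ by $m-k$ Poisson brackets with $y_1y_2$. (This also
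applies to the reducible group $G(2,2,2)$.)

Let $r\geq3$, and apply Lemma \ref{lifting} with $\tilde\Gamma=G(m,1,r)$. At depth $\nu$ we have a
homogeneous eigenvector $v$ with $\sigma(v)=E_{k,j}$ and
\begin{equation}\label{cong}
v\equiv t_H\pmod{\W_H+\F^{>\nu}}.
\end{equation}
We show that $t_H\in A_H$. By symmetry it is enough to treat the $m$ hyperplanes $x_1=\zeta x_2$,
which belong to the dihedral group $\Gamma'=G(m,m,2)$. From now on $H$ is one of these.

For a monomial, let $q_i$ be the number of its factors $\partial^nx_i,\partial^n\psi_i$ minus the
number of its factors $\partial^ny_i,\partial^n\chi_i$. Let $\Delta'$ be the weight carried by the
indices $1$ and $2$. We claim that every monomial of $t_H$ satisfies
\begin{equation}\label{small}
q_1+q_2=2k-m,\qquad\Delta'\leq m/2 .
\end{equation}
Equivariance under the stabilizer of $H$ gives $q_i\equiv k$ for $i\geq3$ and $q_1+q_2\equiv2k$,
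modulo $m$. Let $l$ be the affine function with $l(k)=k$ and $l(k-m)=m-k$. Then $|z|\geq l(z)$
outside the open interval $(k-m,k)$. The sum $\sum_iq_i$ is the same as for $E_{k,j}$, so
$\sum_il(q_i)=2\Delta$, where $\Delta$ is the weight of $E_{k,j}$.

Each index $i\geq3$ occurs in at least $l(q_i)$ factors. If $q_1+q_2\neq2k-m$, then $(q_1+q_2)/2$ lies
outside the interval, so the indices $1$ and $2$ occur in at least $l(q_1)+l(q_2)$ factors. This is
impossible, since the monomial has only $2(\Delta-\nu)$ factors. Thus $q_1+q_2=2k-m$ and
$l(q_1)+l(q_2)=m$. The other indices carry weight at least $\Delta-m/2$, which proves \eqref{small}.

Next we clear the other denominators. The polynomial $u=\delta/(x_1^m-x_2^m)$ is invariant under
$G(m,1,2)$, and $u_0=u|_{x_1=x_2=0}$ is nonzero. The operator $u_{(-1)}$ is the sum of multiplication
by $u$ and a commuting locally nilpotent operator. So for $K$ large,
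$u_{(-1)}^Kv\in P[(x_1^m-x_2^m)^{-1}]$. This algebra is graded by $q_1+q_2$ and $\Delta'$. Let $v'$ be
the sum of the components of $u_{(-1)}^Kv$ that satisfy \eqref{small}.

The torus defining these two gradings preserves $\F^{>\nu}$. It also preserves $\W_H$, which is the
localization of $\W_\pm\otimes P(H)$. Therefore \eqref{cong} and \eqref{small} give
\begin{equation}\label{cong2}
v'\equiv u_0^Kt_H\pmod{\W_H+\F^{>\nu}}.
\end{equation}

Suppose that the symbol of $v'$ has depth at most $\nu$. By \eqref{cong2} it is regular along each
$H$, so it is a polynomial. As $v'$ is an eigenvector of $G(m,1,2)$, its monomials have
$q_1\equiv q_2\equiv k$ modulo $m$. By \eqref{small}, one of $q_1,q_2$ is at least $k$ and the other is
at most $k-m$. Since $\Delta'\leq m/2$, the factors with indices $1$ and $2$ are exactly
$x_1^ky_2^{m-k}$ or $x_2^ky_1^{m-k}$. So the symbol is $E'$ times a polynomial in the remaining
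variables.

By the case $r=2$ and \eqref{product}, this symbol lifts to $\W_{\Gamma'}$. We may choose the lift with
the same eigenvalues and satisfying \eqref{small}. Subtract it from $v'$ and repeat. We conclude that
$v'\in\W_{\Gamma'}+\F^{>\nu}$. Now \eqref{cong2} gives $u_0^Kt_H\in A_H$, and $u_0$ is a unit of
$\cO_H$.
\end{proof}

Putting these lemmas together, we obtain Theorem \ref{main2}(3).

\begin{theorem}
For $\Gamma=G(m,m,r)$ we have $R(\W_\Gamma)_{\mathrm{red}}=A^0=\C[\M_\Gamma]$.
\end{theorem}
\begin{proof}
The first equality is Theorem \ref{nil}. The algebra $A^0$ contains $[xy]$, $[x^2y^2]$, and all
$[x^{nm}]$ and $[y^{nm}]$. Since $[x^2y^2]\circ[x^ay^a]=2a[x^{a+1}y^{a+1}]$, it contains all
$[x^ay^a]$. The elements
\[
[x^{nm}]\circ[x^{a+1}y^{a+1}],\qquad[x^{a+1}y^{a+1}]\circ[y^{nm}]\qquad(n\geq1)
\]
are nonzero multiples of $[x^{a+nm}y^a]$ and $[x^ay^{a+nm}]$. So $A^0$ contains $[\theta]$ for every
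$\theta\in B_0$, and these power sums generate $\operatorname{Sym}^r(B_0)$.

For a monomial $\theta\in B_0$, apply Lemma \ref{half} with $[\theta xy]$ on either side. This shows
that $A^0$ is stable under the derivations
\[
\sum_i\theta(x_i,y_i)\,x_i\partial_{x_i},\qquad\sum_i\theta(x_i,y_i)\,y_i\partial_{y_i}.
\]

Let $0<k<m$, and call $x^k$ and $y^{m-k}$ the \textit{basic} monomials of $B_k$. Every monomial of
$B_k$ is a basic one times a monomial $\theta\in B_0$. We show that a symmetric product
$\mu_1\cdots\mu_r$ of monomials of $B_k$ lies in $A^0$, by induction on the number $n$ of non-basic
factors. The case $n=0$ is Lemma \ref{Ekj}.

If $\mu_1=\theta\mu_1'$ with $\mu_1'$ basic and $\theta\neq1$, apply to $\mu_1'\mu_2\cdots\mu_r$ the
derivation above that does not kill $\mu_1'$. It kills the other basic monomial. The result is
therefore a positive multiple of $\mu_1\cdots\mu_r$, plus products with fewer than $n$ non-basic
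factors. Hence $\operatorname{Sym}^r(B_k)\subset A^0$, and the theorem follows from
\eqref{invariants}.
\end{proof}

\begin{thebibliography}{CSYZ}

\bibitem[Ad]{Ad} D. Adamovi\'c, A realization of certain modules for the $N=4$ superconformal algebra
and the affine Lie algebra $A_2^{(1)}$, Transform. Groups 21 (2016), 299--327; arXiv:1407.1527.

\bibitem[AT]{AT} O. Aharony, Y. Tachikawa, S-folds and 4d $\mathcal N=3$ superconformal field
theories, JHEP 06 (2016), 044.

\bibitem[Ar]{Ar} T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras,
Math. Z. 270 (2012), 559--575.

\bibitem[ADS]{ADS} T. Arakawa, X. Dai, B. Song, Faithful localization of vertex algebra modules,
arXiv:2610.34953.

\bibitem[AFM]{AFM} T. Arakawa, A. E. V. Ferrari, S. M\"oller, Vertex superalgebras for hypertoric
varieties and 3d abelian gauge theories, arXiv:2606.24708.

\bibitem[AKM]{AKM} T. Arakawa, T. Kuwabara, S. M\"oller, Hilbert schemes of points in the plane and
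quasi-lisse vertex algebras with $\mathcal N=4$ symmetry, arXiv:2309.17308.

\bibitem[BR]{BR} C. Beem, L. Rastelli, Vertex operator algebras, Higgs branches, and modular
differential equations, JHEP 08 (2018), 114.

\bibitem[Be]{Be} G. Bellamy, On singular Calogero--Moser spaces, Bull. Lond. Math. Soc. 41 (2009),
315--326.

\bibitem[BMR]{BMR} F. Bonetti, C. Meneghelli, L. Rastelli, VOAs labelled by complex reflection groups
and 4d SCFTs, JHEP 05 (2019), 155; arXiv:1810.03612.

\bibitem[CV]{CV} O. Chalykh, A. Veselov, Commutative rings of partial differential operators and Lie
algebras, Comm. Math. Phys. 126 (1990), 597--611.

\bibitem[CSYZ]{CSYZ} I. Coman, M. Shim, M. Yamazaki, Y. Zhou, Chiralization of quiver varieties,
arXiv:2606.23807.

\bibitem[CNS]{CNS} T. Creutzig, S. Nakatsuka, S. Sugimoto, Quasi-lisse extension of affine
$\mathfrak{sl}_2$ \`a la Feigin--Tipunin, Adv. Math. 448 (2024).

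\bibitem[FT]{FT} B. Feigin, I. Tipunin, Logarithmic CFTs connected with simple Lie algebras,
arXiv:1002.5047.

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang, J. Lepowsky, On axiomatic approaches to vertex operator
algebras and modules, Mem. Amer. Math. Soc. 104 (1993).

\bibitem[GR]{GR} I. Garc\'ia-Etxebarria, D. Regalado, $\mathcal N=3$ four dimensional field theories,
JHEP 03 (2016), 083.

\bibitem[Ha]{Ha} R. Hartshorne, Residues and duality, Lecture Notes in Math. 20, Springer, 1966.

\bibitem[He]{He} Y. He, Casimir multiplets suffice: strong generation in $\mathcal N=4$ $SU(N)$ SYM,
arXiv:2610.24594.

\bibitem[LS]{LS} T. Levasseur, J. T. Stafford, Invariant differential operators and an homomorphism of
Harish-Chandra, J. Amer. Math. Soc. 8 (1995), 365--372.

\bibitem[Li]{Li} H. Li, Symmetric invariant bilinear forms on vertex operator algebras,
J. Pure Appl. Algebra 96 (1994), 279--297.

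\bibitem[MSV]{MSV} F. Malikov, V. Schechtman, A. Vaintrob, Chiral de Rham complex,
Comm. Math. Phys. 204 (1999), 439--473.

\bibitem[MP]{MP} A. Moy, G. Prasad, Unrefined minimal $K$-types for $p$-adic groups,
Invent. Math. 116 (1994), 393--408.

\bibitem[OT]{OT} P. Orlik, H. Terao, Arrangements of hyperplanes, Springer, 1992.

\bibitem[St]{St} R. Steinberg, Differential equations invariant under finite reflection groups,
Trans. Amer. Math. Soc. 112 (1964), 392--400.

\bibitem[Sug]{Sug} S. Sugimoto, On the Feigin--Tipunin conjecture, Selecta Math. (N.S.) 27 (2021),
Paper No. 86.

\bibitem[SL]{SL} S. Sugimoto, H. Li, A Lie algebraic pattern behind logarithmic CFTs,
arXiv:2409.07381.

\end{thebibliography}

\end{document}
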